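# Alternating groups with few ramified primes

Claude

*Autonomous unpublished manuscript*

## 1. How many primes must ramify?

By Minkowski's theorem, every number field other than $\mathbb Q$ is ramified at some prime. Now prescribe the Galois group. Must a large group be paid for with many ramified primes?

For a finite group $G\ne1$, let $m(G)$ be the least number of places of $\mathbb Q$, the infinite one included, which ramify in a Galois extension with group $G$. Let $m_0(G)$ be the corresponding minimum when only prime numbers are counted. Thus $m(G)\le m_0(G)+1$.

## 2. Conjectures

Class field theory shows that $m(G)$ is at least the number of generators of the abelianization of $G$. Boston and Markin [BM] conjectured that equality holds, except that $m(G)=1$ when $G$ is perfect. In particular they predict $m(S_n)=m(A_n)=1$, and $m(G^k)=1$ for all powers of a perfect group $G$. Two weaker questions come first.

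**Boundedness Question.** Is $m(A_n)$ bounded independently of $n$?

**Growth Question.** If $G$ is perfect, does $m(G^k)$ grow more slowly than $k$?

We answer the first question affirmatively. We answer the second affirmatively for a class of groups which includes every simple $A_n$ and the Monster. The Boston–Markin conjecture itself remains open for these groups.

## 3. Some history

Under Schinzel's Hypothesis H, Plans [P] obtained $m_0(S_n)=1$, and Bary-Soroker, Entin and Fehm [BEF] obtained $m(S_n)=1$. The best unconditional results are those of Bary-Soroker and Schlank [BS]. They proved that $m(S_n)\le4$, and that $m(G^k)=O(k)$ whenever $G$ is the group of a regular extension of $\mathbb Q(s)$. To our knowledge, no uniform bound for $m(A_n)$ was known, nor any sublinear bound for the powers of a perfect group.

The method of [BS], which we follow in §5, is to specialize a covering of the line at points where the equation of its branch locus has few prime factors. One pays for those factors, and also for the primes which ramify in every specialization.

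For $A_n$ these two costs pull against each other. Mestre's coverings [M] have specializations unramified at any given primes [PV1], but their number of branch points grows with $n$. Trinomials give only three branch points, but Plans and Vila [PV2] showed that, for many $n$, a trinomial with square discriminant cannot avoid certain primes. Our main new ingredient is a pair of coverings with four branch points for which no prime is forced to ramify.

## 4. The results

We use three polynomials in $X$ with a parameter $t$, called natural, flat and sharp:

$$
\begin{aligned}
f^\natural&=X^{n-1}(X-1)-t,\\
f^\flat&=(X-1)^c(X+4)^c-tX^2 &&(n=2c\equiv2\bmod4),\\
f^\sharp&=X^{n-3}(X-5)^2(X-r)-t &&(n\equiv3\bmod 4).
\end{aligned}
$$

Here $r=4$ if $n\equiv3\bmod8$, and $r=1$ if $n\equiv7\bmod8$. They lead to the following bounds, all unconditional.

**(I)** If $n\ge3$, then $m_0(S_n)\le2$.

**(II)** Let $n\ge4$.

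- (II.1) If $n\equiv0,1\bmod8$ and $n$ is not an odd square, then $m_0(A_n)\le2$.
- (II.2) If $n\equiv0,1\bmod4$, then $m_0(A_n)\le3$.
- (II.3) If $n\equiv2\bmod4$, then $m_0(A_n)\le4$.
- (II.4) If $n\equiv3\bmod4$, then $m_0(A_n)\le5$.

**(III)** Let $G\neq1$ be perfect. Suppose that $G$ is the group of a regular Galois extension of $\mathbb Q(s)$ with three branch points, at least one of them rational. Then for $k\ge3$,
$$m(G^k)\ll_G(\log k)^2\log\log k .$$

The groups $S_2$ and $A_3$ are realized by $\mathbb Q(\sqrt5)$ and the cubic subfield of $\mathbb Q(\zeta_7)$. The hypothesis of (III) holds for the Monster by Thompson [T], and for $A_n$ with $n\ge5$ by §8. So we have three corollaries.

**First Corollary.** $m(A_n)\le6$ for every $n\ge3$.

**Second Corollary.** $m(S_n)\le3$ for every $n\ge2$.

**Third Corollary.** If $G$ is the Monster, or $A_n$ with $n\ge5$, then $m(G^k)\ll_G(\log k)^2\log\log k$.

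The tools are prepared in §§5–7. Claims (I) and (II) are proved in §§8–10, and (III) in §11.

## 5. Specializing

Let $E/\mathbb Q(s)$ be a Galois extension with group $G$ which is *regular*, meaning that $\mathbb Q$ is algebraically closed in $E$. A *branch form* is a primitive squarefree binary form $B(x,y)$ over $\mathbb Z$ which vanishes at every branch point $s=x/y$.

Let $K\supset\mathbb Q$ be a field, and let $\sigma\in\mathbb P^1(K)$ not be a branch point. Specializing at $\sigma$ gives a homomorphism from the absolute Galois group of $K$ to $G$, defined up to conjugacy. For $K=\mathbb Q$, let $E_\sigma$ be the field which it cuts out. We need three standard facts.

**(5.1)** (Beckmann [Be, Proposition 4.2].) There is a finite set $S_0$ of primes with the following property. Let $p\notin S_0$, and let $x,y$ be $p$-integral rational numbers with $B(x,y)\ne0$. If $p\nmid B(x,y)$, then $p$ is unramified in $E_{x/y}$. If $p$ divides $B(x,y)$ exactly once, then the inertia group at $p$ is conjugate to the inertia group of $E/\mathbb Q(s)$ at a zero of $B$.

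**(5.2)** (Krasner's lemma.) For $K=\mathbb Q_p$, the conjugacy class of the homomorphism is a locally constant function of $\sigma$.

**(5.3)** There are a number $\sigma\in\mathbb Q^\times$, not a zero of $B$, and a finite set $H$ of primes unramified in $E_\sigma$, such that $E_{\sigma'}$ has group $G$ for every rational $\sigma'$ close enough to $\sigma$ at the primes of $H$. The set $H$ can be chosen disjoint from any given finite set.

For (5.3), take $\sigma$ from Hilbert's irreducibility theorem. By Chebotarev's theorem, choose $H$ so that its Frobenius classes exhaust the conjugacy classes of $G$. Now use (5.2) and the fact that a proper subgroup misses some class.

Call a prime $p$ *avoidable* if the specialization at some point of $\mathbb P^1(\mathbb Q_p)$ is unramified. Let $U$ be a finite set containing all primes which are not avoidable, and let $B_1,B_2,\dots$ be the irreducible factors of $B$.

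Let $S$ be a finite set of primes containing $2,3,5$, $S_0$ and $U$. For each quadratic factor $Q$ of $B$, let it also contain the primes dividing $Q(1,0)\,Q(0,1)\operatorname{Disc}Q$. Finally adjoin to it a set $H$ as in (5.3), chosen disjoint from the primes listed so far.

For each $p\in S$ pick $\sigma_p\in\mathbb Q_p^\times$ which is not a zero of $B$. For $p\in H$ take $\sigma_p=\sigma$. For $p\notin U\cup H$ take a point with unramified specialization, as (5.2) permits. Put
$$
\lambda=\prod_{p\in S}p^{v_p(\sigma_p)},\qquad b_i=\prod_{p\in S}p^{v_p(B_i(\sigma_p,1))},\qquad C_i(x,y)=B_i(\lambda x,y)/b_i .
$$
Let $M=\prod_{p\in S}p^a$ with $a$ large, and choose an integer $x_0$ with $x_0\equiv\sigma_p/\lambda\bmod p^a$ for all $p\in S$. If $x\equiv x_0$ and $y\equiv1\bmod M$, then $(\lambda x,y)$ is $p$-adically close to $(\sigma_p,1)$ for every $p\in S$. So (5.1)–(5.3) give the following.

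**Specialization Principle.** *The polynomials $C_i(x_0+Mz_1,\,1+Mz_2)$ have integer coefficients and reduce to nonzero constants modulo each prime of $S$. For all integers $x\equiv x_0$ and $y\equiv1\bmod M$, the field $E_{\lambda x/y}$ has group $G$, and each prime which ramifies in it either lies in $U$ or divides some $C_i(x,y)$.*

## 6. Counting prime factors

Let $Q$ denote an irreducible quadratic form, and $C$ the corresponding $C_i$.

**Counting Principle.**

- (a) *If $B=yQ$, then $m_0(G)\le|U|+2$.*
- (b) *If $B$ is a product of $l\le4$ linear forms, then $m_0(G)\le|U|+l$.*
- (c) *If $B=xyQ$, then $m_0(G)\le|U|+5$.*

For (a) we use Iwaniec's theorem [I1], proved in detail for general polynomials in [L]. It says that a primitive irreducible quadratic in $\mathbb Z[z]$, with positive leading coefficient and odd constant term, infinitely often takes values with at most two prime factors. Take $y=1$ and apply it to $\pm C(x_0+Mz,1)$. This polynomial is primitive, because its constant term is prime to $M$ and its leading coefficient has no prime factor outside $S$.

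For (b) we use a theorem of Green and Tao [GT, Corollaries 1.7 and 1.9]. Take at most four integral affine-linear forms in two variables. Suppose that their linear parts are pairwise non-proportional and simultaneously positive somewhere, and that no prime divides their product at every integer point. Then they are simultaneously prime at infinitely many integer points.

Apply this to the forms $\pm C_i(x_0+Mz_1,1+Mz_2)$, with suitable signs. The primes of $S$ divide none of their values. Modulo any other prime $p$, the forms vanish on at most four lines, and these do not cover the plane since $p\ge7$.

Part (c) follows from the next lemma.

**Sieve Lemma.** *There are primes $x\equiv x_0$ and $y\equiv1\bmod M$ for which $C(x,y)$ has at most three distinct prime factors.*

To see this, let $N$ be large. Let $P_1$ and $P_2$ be the sets of primes in $(N,2N]$ congruent modulo $M$ to $x_0$ and to $1$ respectively. Let $\mathcal A$ be the sequence of the numbers $|C(x,y)|$ with $(x,y)\in P_1\times P_2$. It has $Z\asymp N^2(\log N)^{-2}$ terms, and each term is $O(N^2)$ and prime to $M$.

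Put $D=N^{0.99}$, and let $d<D$ be squarefree and prime to $M$. Let $\rho(d)$ be the number of roots $\nu$ of $Q(\lambda\nu,1)$ modulo $d$. These roots are units, and $\rho(p)=1+\chi(p)$, where $\chi$ is the quadratic character of the splitting field of $Q$. Moreover $d\mid C(x,y)$ exactly when $x\equiv\nu y\bmod d$ for one of these roots.

For units $a$ modulo $d$, put
$$
\epsilon_i(d,a)=\#\{\ell\in P_i:\ell\equiv a\bmod d\}-\frac{|P_i|}{\varphi(d)},\qquad W(d)=\sum_{i,a}\epsilon_i(d,a)^2 .
$$
The subsequence $\mathcal A_d$ of terms divisible by $d$ then has $g(d)Z+r_d$ terms, where $g=\rho/\varphi$ and
$$
r_d=\sum_\nu\sum_a\epsilon_1(d,\nu a)\,\epsilon_2(d,a),\qquad |r_d|\le2^{\omega(d)}W(d).
$$
The Barban–Davenport–Halberstam theorem [D, Chapter 29], applied to the moduli $Md$, gives $\sum_{d<D}W(d)\ll N^2(\log N)^{-12}$. Trivially $W(d)\ll N^2/d$. Hence, by Cauchy's inequality,
$$
\sum_{d<D}|r_d|\ll\Big(N^2\sum_{d<D}\frac{4^{\omega(d)}}d\Big)^{1/2}\Big(\sum_{d<D}W(d)\Big)^{1/2}\ll\frac{N^2}{(\log N)^4}.\tag{6.1}
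$$

Put $z=D^{1/4}$ and $w=D^{3/5}$. The function $g$ is a sieve density of dimension one, and
$$V=\prod_{p<z,\ p\nmid M}(1-g(p))\asymp\frac1{\log N}.$$
Write $\mathcal S(\cdot)$ for the number of terms with no prime factor below $z$. At level $z^u$, the linear sieve [I2] has upper bound factor $2e^\gamma/u$ for $1\le u\le3$, and lower bound factor $\frac12e^\gamma\log3$ for $u=4$.

Apply the lower bound to $\mathcal A$ at level $D$. For $z\le p=D^\alpha<w$, apply the upper bound to $\mathcal A_p$ at level $D/p=z^{4(1-\alpha)}$. By (6.1) the remainders total $o(ZV)$. Therefore
$$
\mathcal S(\mathcal A)-\frac12\sum_{z\le p<w}\mathcal S(\mathcal A_p)\ \ge\ \frac{e^\gamma}2ZV\Big(\log3-\frac12\int_{1/4}^{3/5}\frac{d\alpha}{\alpha(1-\alpha)}+o(1)\Big).
$$
The integral equals $\log\frac92$, so the bracket tends to $\frac12\log2>0$.

Thus some term has no prime factor below $z$ and at most one in $[z,w)$. If it had four distinct prime factors, it would be at least $zw^3=D^{2.05}>N^{2.02}$, which is impossible. This proves the lemma.

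## 7. Cusps and conics

Let $\Phi=P/R$, where $P,R\in\mathbb Q[X]$ are coprime and $P$ is monic of degree $n>\deg R$. Put $f_t=P-tR$. Let $L$ be its splitting field over $\mathbb Q(t)$, and $\Delta(t)$ its discriminant in $X$. Call $t=0$ and $t=\infty$ the *cusps*. We make two assumptions.

**(7.1)** The zeros and poles of $\Phi$ are rational, and their orders have greatest common divisor $1$.

**(7.2)** The remaining critical points of $\Phi$ are simple and have distinct critical values $t_j$.

Inertia over a point of the $t$-line is generated by a permutation whose cycle lengths are the ramification indices above that point; compare the Cycle Lemma of [A, §19]. So inertia over each $t_j$ is generated by a transposition, and $t_j$ is a simple zero of $\Delta$.

Work over $\overline{\mathbb Q}(t)$, and consider the normal subgroup generated by these transpositions. Its fixed field is branched only at the cusps, so it is obtained by extracting a root of $t$. If the subgroup has $d$ orbits on the roots of $f_t$, it follows that $t^{1/d}\in\overline{\mathbb Q}(X)$. Then $\Phi$ is a $d$-th power, and $d=1$ by (7.1). A transitive group generated by transpositions is the full symmetric group. This proves:

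**Transposition Lemma.** *The extension $L/\mathbb Q(t)$ is regular, with group $S_n$.*

Next fix a cusp. Let the points above it have orders $e_i$, and let $\kappa_i$ be the leading coefficients of $\Phi$ there. Near the $i$-th point we can write $\Phi=\kappa_i w^{\pm e_i}$, where the local parameter $w$ is a power series over $\mathbb Q$ converging $p$-adically for every $p$. Hence the algebra defined by $f_t$ is
$$
\prod_i K[Y]/(Y^{e_i}-t/\kappa_i).\tag{7.3}
$$
This holds when $K$ is the completion of $\mathbb Q(t)$ at the cusp. It also holds when $K=\mathbb Q_p$ and $t\in\mathbb Q_p$ is close enough to the cusp.

Modulo squares, $\Delta(t)$ is the product of the discriminants of the factors in (7.3). These are
$$
e_i^*=(-1)^{(e_i-1)/2}e_i\quad(e_i\text{ odd}),\qquad (-1)^{e_i/2+1}\,t/\kappa_i\quad(e_i\text{ even}).\tag{7.4}
$$

Now let $\Gamma$ be a conic $\eta^2=q(t)$, where $q\in\mathbb Q[t]$ is squarefree of degree $1$ or $2$ and vanishes at every $t_j$. Suppose that $\Gamma$ has a rational point. Write its function field as $\mathbb Q(s)$, and put $E=L(s)$. By Abhyankar's lemma, $E/\mathbb Q(s)$ is branched only at points above the cusps.

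If $\Delta/q$ is a square in $\mathbb Q(t)$, we call $\Gamma$ the *sign conic*; then $E/\mathbb Q(s)$ is regular with group $A_n$. If $\sqrt q$ and $\sqrt\Delta$ have different branch points, then $E/\mathbb Q(s)$ is regular with group $S_n$.

In either case, $p$ is avoidable as soon as there is $t\in\mathbb Q_p$ such that $q(t)$ is a nonzero square and $f_t$ is *unramified*. By this we mean that $f_t$ is separable and splits over an unramified extension of $\mathbb Q_p$.

**Cusp Lemma.** *Suppose that the orders $e_i$ above a cusp are prime to $p$, and that some integer $a$ satisfies $a\equiv v_p(\kappa_i)\bmod e_i$ for all $i$. Then $p$ is avoidable in each of the following cases.*

1. *The conic $\Gamma$ has two distinct $\mathbb Q_p$-points above the cusp.*
2. *The conic $\Gamma$ is branched at the cusp, and all $e_i$ are odd.*
3. *The conic $\Gamma$ is branched at the cusp, and is the sign conic.*

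Indeed, let $e$ be the least common multiple of the $e_i$. By (7.3), $f_t$ is unramified whenever $t$ is near the cusp and $v_p(t)\equiv a\bmod e$. In case 1, $q(t)$ is a square for all such $t$.

In the other two cases, $q(t)$ is a constant times $t$ modulo squares, for $t$ near the cusp. In case 2, $e$ is odd, so we may prescribe the square class of $t$ as well as $v_p(t)$ modulo $e$. In case 3, $v_p(q(t))$ is even because $f_t$ is unramified. So multiplying $t$ by a suitable unit makes $q(t)$ a square.

## 8. The natural polynomial

Take $\Phi=X^{n-1}(X-1)$ with $n\ge3$. Its zeros have orders $n-1$ and $1$, its pole has order $n$, and all the $\kappa_i$ are $\pm1$. There is one further critical point, $(n-1)/n$. It is simple and its critical value $t_1$ is rational. So (7.1) and (7.2) hold.

Let $e$ be the even and $o$ the odd member of $\{n-1,n\}$. We speak accordingly of the *even cusp* and the *odd cusp*.

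To obtain $S_n$, put
$$q=(1-o)(1-t/t_1)\quad(n\text{ odd}),\qquad q=(1-o)\,t(t-t_1)\quad(n\text{ even}).$$
This conic is branched at $t_1$ and at the odd cusp, so it has rational points. By (7.4), $\sqrt\Delta$ is branched at $t_1$ and at the even cusp. So the group of $E$ is $S_n$.

The two points above the even cusp are conjugate over the imaginary field $\mathbb Q(\sqrt{1-o})$. Placing the point above the odd cusp at $s=\infty$, we get a branch form $yQ$ with $Q$ irreducible.

If $p\nmid o$, case 2 of the Cusp Lemma applies at the odd cusp. If $p\mid o$, then $1-o$ is a square in $\mathbb Q_p$ and $p\nmid e$, so case 1 applies at the even cusp. Every prime is therefore avoidable, and part (a) of the Counting Principle gives $m_0(S_n)\le2$.

To obtain $A_n$, take the sign conic, which again has a rational point above $t_1$. It has one rational point above the even cusp, which we place at $s=\infty$. By (7.4), its two points above the odd cusp are defined over $\mathbb Q(\sqrt{o^*})$. For every $n\ge5$ the group $A_n$ is not cyclic, so all three points are branch points, and $A_n$ satisfies the hypothesis of (III).

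Now suppose that $n\equiv0,1\bmod4$. Then $o^*=1-n$ or $o^*=n$ respectively, so $o^*\equiv1\bmod e$.

If $p\nmid e$, case 3 applies at the even cusp. If $p\mid e$ is odd, then $o^*$ is a square in $\mathbb Q_p$, and case 1 applies at the odd cusp. The same is true for $p=2$ when $8\mid e$. So we may take $U=\emptyset$ if $n\equiv0,1\bmod8$, and $U=\{2\}$ otherwise.

If $o^*$ is not a square in $\mathbb Q$, part (a) of the Counting Principle gives $m_0(A_n)\le|U|+2$. If it is a square, then $n$ is an odd square, so $U=\emptyset$ and the three branch points are rational. Part (b) then gives $m_0(A_n)\le3$.

**Summary about the natural polynomial.** *Claims (I), (II.1) and (II.2) hold, and $A_n$ satisfies the hypothesis of (III) for all $n\ge5$.*

## 9. The flat polynomial

Let $n=2c$ with $c\ge3$ odd, and take $\Phi=(X-1)^c(X+4)^c/X^2$. Its zeros and poles are as follows.

| point | cusp | order | $\kappa$ |
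|---|---|---|---|
| $1$ | $0$ | $c$ | $5^c$ |
| $-4$ | $0$ | $c$ | $(-5)^c/16$ |
| $0$ | $\infty$ | $2$ | $(-4)^c$ |
| $\infty$ | $\infty$ | $n-2$ | $1$ |

So (7.1) holds. The other critical points are the roots of
$$(n-2)X^2+(3c-6)X+8 .$$
The middle coefficient is odd. By the Newton polygon, the roots lie in $\mathbb Q_2$ and have valuations $3$ and $-b$, where $b=v_2(n-2)\ge2$. Hence the critical values lie in $\mathbb Q_2$ and satisfy
$$v_2(t_1)=2c-6,\qquad v_2(t_2)=-b(n-2).\tag{9.1}$$
In particular they are distinct, and (7.2) holds.

Thus $\Delta=t^{n-2}q(t)$ with $q=q_2(t-t_1)(t-t_2)$. By (7.4), the square class of $\Delta$ is $(c^*)^2$ at $t=0$, and is $(-t)(-t)$ at $t=\infty$. So $q(0)$ and $q_2$ are both squares in $\mathbb Q$. The sign conic therefore has four rational points above the cusps, and we get a branch form with four linear factors.

Let $p$ be odd. If $p\nmid c$, case 1 of the Cusp Lemma applies at $t=0$, with $a=0$. If $p\mid c$, then $p\nmid n-2$, and case 1 applies at $t=\infty$, again with $a=0$.

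It remains to treat $p=2$. By (9.1) we can write $-t_2=u/4^j$, with $u$ a $2$-adic unit and $j\ge4$. Put $t=t_1+u$ if $c\ge5$, and $t=t_1+4u$ if $c=3$. By (9.1), $t$ is a unit in both cases. Both $t-t_1$ and $t-t_2=-t_2(1-t/t_2)$ equal $u$ modulo squares. Hence $q(t)$ and $\Delta(t)$ are nonzero squares in $\mathbb Q_2$.

Modulo $2$ we have
$$f^\flat\equiv X^2\,\big(X^{c-2}(X+1)^c+1\big).$$
The second factor has derivative $X^{c-3}(X+1)^{c-1}$ and does not vanish at $0$ or $1$. So it is separable and prime to $X$.

By Hensel's lemma, $f^\flat$ is the product of a quadratic and an unramified polynomial. Since $\Delta(t)$ is a square, these two factors have the same discriminant modulo squares. So the quadratic is unramified too, and $2$ is avoidable.

We may therefore apply part (b) of the Counting Principle with $U=\emptyset$ and $l=4$.

**Summary about the flat polynomial.** *For $n\equiv2\bmod4$ with $n\ge6$, there is a regular $A_n$-extension of $\mathbb Q(s)$, unbranched outside four rational points, for which every prime is avoidable. Hence (II.3) holds.*

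## 10. The sharp polynomial

Let $n\ge7$ with $n\equiv3\bmod4$, and take $\Phi=X^{n-3}(X-5)^2(X-r)$, with $r\in\{1,4\}$ as in §4. The zeros $0,5,r$ have orders $n-3,2,1$, so (7.1) holds. The leading coefficients at $0$ and $5$ are $-25r$ and $5^{n-3}(5-r)$. We have $\Phi'=X^{n-4}(X-5)h(X)$, where
$$h=(n-3)(X-5)(X-r)+2X(X-r)+X(X-5).$$
By Rolle's theorem, $h$ has one root in $(0,r)$, where $\Phi<0$, and one in $(r,5)$, where $\Phi>0$. So (7.2) holds.

Let $\xi_1,\dots,\xi_n$ be the roots of $f^\sharp$. Both $\prod\xi_i$ and $\prod(\xi_i-5)$ equal $\pm t$. Hence
$$\Delta=t^{n-3}q(t),\qquad q(t)=\pm\prod_ih(\xi_i)\in\mathbb Z[t],\tag{10.1}$$
and $q$ is quadratic with roots $t_1,t_2$.

By (7.4), the square class of $\Delta$ at $t=0$ is $r(5-r)=4$. At $t=\infty$ it is $n^*=-n$. So the sign conic has two rational points above $t=0$, which we place at $s=0$ and $s=\infty$. Its points above $t=\infty$ are conjugate over $\mathbb Q(\sqrt{-n})$. We get a branch form $xyQ$ with $Q$ irreducible.

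There are five kinds of primes to consider.

*(i) $p\nmid n-3$.* Then $p$ is odd, and the two leading coefficients above have even valuation. Case 1 of the Cusp Lemma applies at $t=0$, with $a=v_p(25)$.

*(ii) $p\mid n-3$ and $p\equiv1\bmod3$.* Then $-n\equiv-3$ is a nonzero square modulo $p$. Case 1 applies at $t=\infty$.

*(iii) $p\mid n-3$, with $p$ odd and $p\equiv2\bmod3$.* Modulo $p$ we have $h\equiv3X(X-\theta)$, where $\theta=(2r+5)/3$. The three numbers
$$3\theta\in\{7,13\},\qquad 3(\theta-5)\in\{-8,-2\},\qquad 3(\theta-r)\in\{4,1\}$$
are units at $p$. So $\Phi(\theta)\not\equiv0$, and (10.1) gives
$$q(t)\equiv\pm3^n\,t\,(t-\Phi(\theta))\bmod p .$$
The conic $\eta^2=q(t)$ is thus smooth modulo $p$, and has $p+1\ge6$ points over $\mathbb F_p$. At most four of them lie at infinity or have $\eta=0$. Hence there is $t\in\mathbb Z_p$ for which $q(t)$ is the square of a unit. This $t$ is a unit, so $\Delta(t)$ is a unit and $f^\sharp$ is unramified.

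*(iv) $p=3$ and $3\mid n-3$.* Now $h\equiv-X\bmod3$, so $q(t)\equiv\pm t$. One of $t=\pm1$ makes $q(t)$ and $\Delta(t)$ squares of units.

*(v) $p=2$.* Take $t=1$. Then $f^\sharp$ is congruent modulo $2$ to
$$F=X^k(X-1)^l-1,$$
where $(k,l)=(n-2,2)$ if $n\equiv3\bmod8$, and $(k,l)=(n-3,3)$ if $n\equiv7\bmod8$. Evaluating $F$ at its critical points $0$, $1$ and $k/n$, and using $n\equiv3\bmod4$, we find
$$\operatorname{Disc}F=(-1)^lk^kl^l-n^n .$$
Modulo $8$ this is $4-3$ in the first case and $0-7$ in the second. So it is the square of a $2$-adic unit.

The rings $\mathbb Z_2[X]/(F)$ and $\mathbb Z_2[X]/(f^\sharp)$ are then étale over $\mathbb Z_2$ and have the same reduction, so they are isomorphic. Thus $f^\sharp$ is unramified and $\Delta(1)=q(1)$ is a square.

Every prime is avoidable, and we apply part (c) of the Counting Principle with $U=\emptyset$.

**Summary about the sharp polynomial.** *For $n\equiv3\bmod4$ with $n\ge7$, there is a regular $A_n$-extension of $\mathbb Q(s)$, unbranched outside two rational points and one conjugate pair, for which every prime is avoidable. Hence (II.4) holds.*

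*Note.* The $5$ in (II.4) would become $3$ if $x$, $y$ and $C(x,y)$ could be made prime together. For work on simultaneous prime values of this kind, see [GS] and [AW]. We have not used it.

## 11. Many fields from few primes

We turn to (III). The idea is to specialize at many points with the same denominator, at which the rest of the branch form has only small prime factors. Such points are found by the pigeonhole argument which Erdős, Stewart and Tijdeman [EST] used for $S$-unit equations.

Let $E/\mathbb Q(s)$ be the given extension. After a change of coordinate over $\mathbb Q$, its branch points are $\infty$ and $\pm\sqrt\delta$, where $\delta$ is a squarefree integer, possibly $1$. So we take $B=y(x^2-\delta y^2)$.

Put $\mathcal O=\mathbb Z[T]/(T^2-\delta)$. The element $x+yT$ has conjugates $x\pm y\sqrt\delta$ and norm $x^2-\delta y^2$. By (5.3) there are an element $u_0\in\mathcal O$ of nonzero norm and a modulus $M$ with the following property: whenever $x+yT\equiv u_0\bmod M$, we have $y\ne0$ and $E_{x/y}$ has group $G$.

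Let $Y$ be large. We choose disjoint sets $\mathcal P_1,\mathcal P_2$, each consisting of $\Lambda\asymp Y/\log Y$ primes $\ell\le Y$ which lie outside $S_0$ and do not divide the norm of $u_0$. To each such $\ell$ we attach an element $\pi_\ell\in1+M\mathcal O$ of norm $\pm\ell$, as follows.

- If $\delta\ne1$, apply the prime ideal theorem to the trivial ray class modulo $2M$ of $\mathbb Q(\sqrt\delta)$. This gives the primes $\ell$ and the elements $\pi_\ell$. After multiplying by a unit congruent to $1$ modulo $2M$, we may assume that both conjugates of $\pi_\ell$ are $O(\sqrt Y)$.
- If $\delta=1$, take primes $\ell\equiv1\bmod2M$. Let $\pi_\ell$ have conjugates $(\ell,1)$ for $\ell\in\mathcal P_1$, and $(1,\ell)$ for $\ell\in\mathcal P_2$.

For a set $I$ consisting of $j\geq1$ primes from $\mathcal P_1$ and $j$ from $\mathcal P_2$, write
$$u_0\prod_{\ell\in I}\pi_\ell=x_I+y_IT,\qquad E_I=E_{x_I/y_I}.$$
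Each $E_I$ has group $G$. There are at least $(\Lambda/j)^{2j}$ such sets, and $|y_I|\le(KY)^j$ for a constant $K\ge1$ independent of $Y$ and $j$. Take
$$j=\Big\lfloor\frac{\Lambda}{2\sqrt{KY}}\Big\rfloor\asymp\frac{\sqrt Y}{\log Y}.$$
Then there are at least $(4KY)^j$ sets and at most $3(KY)^j$ values of $y_I$. So at least $4^j/3$ of the sets share a single value $y_I=y$. We keep only these.

Let $I\ne J$ be two of them, and pick $\ell\in I\setminus J$. The prime $\ell$ divides $x_I^2-\delta y^2$ exactly once. Hence $\ell\nmid y$, and $\ell$ divides $B(x_I,y)$ exactly once. By (5.1), the inertia group at $\ell$ in $E_I$ is conjugate to the inertia group of a branch point.

That inertia group has nontrivial image in every nontrivial quotient of $G$. For otherwise the quotient would belong to a covering with at most two branch points, and would be cyclic, whereas $G$ is perfect. So $\ell$ ramifies in every nontrivial Galois subfield of $E_I$. On the other hand $\ell\nmid B(x_J,y)$, so $\ell$ is unramified in $E_J$. Therefore $E_I\cap E_J=\mathbb Q$.

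The compositum of any $k$ of these fields thus has as its group a subgroup of $G^k$ which maps onto every pair of factors. Such a subgroup is all of $G^k$, by Ribet's lemma [R]. Indeed, for each $i'\ne i$ the subgroup contains elements which are arbitrary in position $i$ and trivial in position $i'$. Their iterated commutators generate the $i$-th factor, because $G$ is perfect.

By (5.1), a prime which ramifies in this compositum lies in $S_0\cup\mathcal P_1\cup\mathcal P_2$, or divides $y$ or the norm of $u_0$. The number of such primes is
$$O(\Lambda+j\log Y)=O(Y/\log Y).$$
Finally, for large $k$ we can make $4^j/3\ge k$ by taking $Y$ to be a sufficiently large constant times $(\log k\,\log\log k)^2$. Then $Y/\log Y\ll(\log k)^2\log\log k$. Smaller values of $k$ are absorbed into the constant, since $m(G^k)$ is nondecreasing in $k$. This proves (III), and with it the three corollaries of §4.
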